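\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}

\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\KK}{\mathrm{K}}
\newcommand{\TT}{\mathrm{T}}
\newcommand{\EE}{\mathrm{E}}
\newcommand{\BB}{\mathrm{B}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Lnf}{L_n^f}
\newcommand{\LTm}{L_{\TT(m)}}
\newcommand{\SpTn}{\mathrm{Sp}_{\TT(n)}}
\newcommand{\dbl}{\mathrm{dbl}}
\newcommand{\Perf}{\mathrm{Perf}}
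\newcommand{\Catperf}{\mathrm{Cat}_{\mathrm{perf}}}
\newcommand{\Kbar}{\overline{\KK}_0}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Burn}{Burn}
\DeclareMathOperator{\coker}{coker}

\title{The Redshift Bound by Counting Homomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We deduce the redshift upper bound of Clausen--Mathew--Naumann--Noel, at all primes and heights, from a relation in the Grothendieck group of dualizable $\TT(n)$-local spectra with an action of $C_p^{n+2}$.
The relation comes from comparing a count of homomorphisms between elementary abelian groups with a dimension in Morava K-theory.
The proof uses no trace methods, purity, Quillen--Lichtenbaum theorem or Galois theory.
\end{abstract}

\section*{Introduction}

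Mitchell showed that the algebraic K-theory of a discrete ring is $\TT(m)$-acyclic for $m \geq 2$ \cite{Mit}.
The redshift conjectures of Ausoni--Rognes \cite{AR} predict that the same happens at every height, and this was confirmed by Clausen--Mathew--Naumann--Noel.
We fix a prime $p$ and write $\Lnf$ for localization at $\Sph[1/p] \oplus \TT(1) \oplus \dots \oplus \TT(n)$.
With this convention, their theorem includes its $p$-local version.

\begin{theorem}[{\cite[Theorem C]{CMNN}, Theorem~\ref{main}}]\label{main-intro}
Let $n \geq 0$, and let $\CC \in \Catperf$ be $\Lnf$-local.
Then
\[
	\LTm \KK(\CC) = 0 \quad \text{whenever } m \geq n+2.
\]
\end{theorem}

We know of two earlier proofs.
The original one uses the theorem of Land--Mathew--Meier--Tamme \cite[Theorem A]{LMMT} to pass to connective rings, where K-theory can be compared with topological cyclic homology.
The recent proof of Ben-Moshe \cite{BM} starts from the Quillen--Lichtenbaum theorem for $\mathrm{BP}\langle n\rangle$ of Hahn--Wilson \cite{HW}.
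It then descends from $\EE_n$, using norms in equivariant K-theory and an unpublished theorem of Burklund--Clausen--Levy on the Galois theory of the $\TT(n)$-local sphere.
Both proofs thus rest on substantial earlier theorems about the chromatic behavior of higher K-theory.

The proof given here needs no such theorem, and its main part takes place in $\KK_0$.
Recall that Artin's theorem writes a multiple of the trivial representation of $C_p^2$ as a combination of representations induced from proper subgroups.
We prove the analogue at height $n$.

\begin{theorem}[Theorem~\ref{swan}]\label{swan-intro}
Let $n \geq 1$.
In $\KK_0(\mathrm{Fun}(\BB C_p^{n+2}, \SpTn^\dbl))$, a nonzero multiple of the unit is a sum of classes induced from proper subgroups.
\end{theorem}

Statements of this kind are called \emph{Swan induction} in \cite{CMNN}, and the observation that they imply chromatic vanishing is made there \cite[Theorem G]{CMNN}.
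That paper proves Swan induction for $\EE_n$ when $p=2$ or $n=1$, and conjectures it for $\EE_n$ in general.
Our contribution is to prove it for $C_p^{n+2}$ at every prime, and already over the $\TT(n)$-local sphere, which is what Theorem~\ref{main-intro} requires.

Let $R(G)$ be the rational Grothendieck ring of dualizable $\TT(n)$-local spectra with $G$-action, modulo induced classes.
The argument runs as follows.
\begin{enumerate}[label=(\arabic*)]
	\item If $G$ is a $p$-group with $R(G) \neq 0$, and the class of $X$ in $R(G)$ is a rational number, then this number is at most $\dim \KK(n)_*X$ (Proposition~\ref{bound}).
	This is the analogue of the fact that a character is bounded by its degree.
	\item Applied to the homotopy orbits of a finite $(G \times A)$-complex, this bounds a weighted count of homomorphisms $G \to A$ (Proposition~\ref{count}).
	\item For a suitable projective space the bound reads $|\mathrm{Sp}_{2k}(\Fp)| \leq p^{2k(n+1)}$, so $R(C_p^{2k}) = 0$ for large $k$ (Proposition~\ref{large}).
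	\item If $R(C_p^r) \neq 0$ and $R(C_p^{r+1}) = 0$, the bound for a point reads $p^r \leq p^{n+1}$.
	This gives Theorem~\ref{swan-intro}.
	\item Hence $\KK(\SpTn^\dbl)$ is $\TT(m)$-acyclic for $m \geq n+2$ (Proposition~\ref{criterion}), and Theorem~\ref{main-intro} follows by induction on $n$.
\end{enumerate}

About K-theory we use only that it is multiplicative and satisfies localization \cite{BGT}.
Besides classical representation theory and the basic properties of $\KK(n)$, $\TT(n)$, $\EE_n$ and $\Lnf$, we use the following four published results, in which $m \geq 1$.
None of them involves algebraic K-theory.
\begin{enumerate}[label=(\alph*)]
	\item\label{nil} A $\KK(m)$-acyclic ring spectrum is $\TT(m)$-acyclic.
	This is a consequence of the nilpotence theorem \cite[Theorem 3]{HS}; see \cite[Lemma 2.3]{LMMT}.
	\item\label{tate} For an action of a finite group $G$ on $X \in \mathrm{Sp}_{\TT(m)}$, the norm $X_{hG} \to X^{hG}$ is an isomorphism in $\mathrm{Sp}_{\TT(m)}$ \cite{Kuhn}.
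	\item\label{hkr} Let $G = C_p^r$ with $r \leq m$.
	There is a faithfully flat $\pi_0\EE_m[1/p]$-algebra $L$ and a $\pi_0\EE_m$-algebra map $\EE_m^0(\BB G) \to L$ taking the class of each finite $G$-set $S$ to $|S^G|$.
	It is the Hopkins--Kuhn--Ravenel character at a surjection $\ZZ_p^m \to G$ \cite[Theorem D and \S 6]{HKR}.
	\item\label{may} A $\KK(m)$-local commutative $\EE_m$-algebra $F$ with $\pi_0F[1/p] = 0$ is zero \cite[Theorem 2.1]{MNN}.
\end{enumerate}

\begin{remark}
Dualizable $\KK(n)$-local $\EE_n$-modules are perfect \cite[Proposition 10.11]{Mat}.
By base change, Theorem~\ref{swan-intro} therefore also holds with $\Perf(\EE_n)$ in place of $\SpTn^\dbl$.
This proves the case $G = C_p^{n+2}$ of the conjecture mentioned above.
\end{remark}

\subsection*{Acknowledgements}

Several ideas are borrowed.
Proposition~\ref{criterion} is \cite[Theorem G]{CMNN}, stated for categories, and the comparison of $\Perf(\Lnf\Sph)$ with $\SpTn^\dbl$ in the last proof appears in \cite[\S 4]{CMNN} and \cite{BM}.
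Proofs of both are included.
The idempotents of Proposition~\ref{idempotent} are Jeff Smith's \cite[Appendix C]{Rav}.
Using them to turn a dimension inequality into an acyclic equivariant object is the method of Kuhn--Lloyd \cite{KL}, on which Proposition~\ref{bound} is modeled.
Our estimate for these idempotents is in the spirit of \cite{COT}.
The use of Heisenberg and symplectic groups was suggested by work of Arone--Lesh \cite{AL}, and that of the K-theory class of $\BB C_p$ by \cite{BCSY}.

\section*{The Proof}

\begin{notn}
Let $\DD \in \CAlg(\Catperf)$, let $G$ be a finite group, and put $\DD^{\BB G} = \mathrm{Fun}(\BB G, \DD)$.
By the projection formula, the classes induced from proper subgroups span an ideal of $\KK_0(\DD^{\BB G})$.
We write $\Kbar(G)$ for the quotient ring and set
\[
	R(G) = \QQ \otimes \Kbar(G).
\]
A finite $G$-complex $Z$ gives an object $\one[Z] = \one \otimes Z_+$ of $\DD^{\BB G}$.
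\end{notn}

The assignment $S \mapsto \one[S]$ on finite $G$-sets defines a ring map from the Burnside ring $\Burn(G)$ to $\KK_0(\DD^{\BB G})$.
Recall that the \emph{marks} $S \mapsto |S^H|$ identify $\QQ \otimes \Burn(G)$ with the ring of $\QQ$-valued functions on conjugacy classes of subgroups.
By induction over cells, the class of $\one[Z]$ is the image of the element $[Z] \in \Burn(G)$ whose marks are the Euler characteristics $\chi(Z^H)$.

Let $\varepsilon_G \in \QQ \otimes \Burn(G)$ have mark $1$ at $G$ and mark $0$ at all proper subgroups.
Then $1 - \varepsilon_G$ is a combination of orbits $G/H$ with $H \neq G$, so $\varepsilon_G$ maps to $1$ in $R(G)$.
Moreover, $\varepsilon_G$ restricts to zero on proper subgroups, so it annihilates induced classes.
Thus
\begin{equation}\label{eps}
	R(G) = 0
	\quad\Longleftrightarrow\quad
	\varepsilon_G \text{ maps to } 0 \text{ in } \QQ \otimes \KK_0(\DD^{\BB G}).
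\end{equation}

We first explain why these rings control higher K-theory.

\begin{prop}\label{criterion}
Let $\DD \in \CAlg(\Catperf)$ and $r \geq 1$.
If $R(C_p^r) = 0$, then $\LTm\KK(\DD) = 0$ for all $m \geq r$.
\end{prop}

\begin{proof}
Put $G = C_p^r$ and $F = L_{\KK(m)}(\EE_m \otimes \KK(\DD))$.
By \eqref{eps}, some $x \in \Burn(G)$ whose mark $N$ at $G$ is nonzero maps to zero in $\KK_0(\DD^{\BB G})$.
The map $\KK(\DD^{\BB G}) \to \KK(\DD)^{\BB G}$ takes the class of $\one[S]$ to the composite
\[
	\BB G \xrightarrow{\ S\ } \mathrm{Fin}^{\simeq} \longrightarrow \DD^{\simeq} \longrightarrow \Omega^\infty\KK(\DD),
\]
which is the image of the stable cohomotopy class of $S$ under the unit $\Sph \to \KK(\DD)$.
Hence the class of $x$ in $\EE_m^0(\BB G)$ maps to zero in
\[
	F^0(\BB G) \cong \pi_0F \otimes_{\pi_0\EE_m} \EE_m^0(\BB G).
\]
This isomorphism holds because $L_{\KK(m)}(\EE_m \otimes \BB G_+)$ is a finite free $\EE_m$-module.
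Applying the character \ref{hkr}, we find that $N = 0$ in the $\QQ$-algebra $\pi_0F \otimes_{\pi_0\EE_m} L$, which is therefore zero.
By faithful flatness $\pi_0F[1/p] = 0$, so $F = 0$ by \ref{may}.
Since $\KK(m)_*\EE_m \neq 0$, the K\"unneth formula shows that $\KK(\DD)$ is $\KK(m)$-acyclic, and \ref{nil} finishes the proof.
\end{proof}

\begin{notn}
From here through Theorem~\ref{swan}, we fix $n \geq 1$ and take $\DD = \SpTn^\dbl$, the category of dualizable $\TT(n)$-local spectra.
Tensor products and homotopy orbits are formed in $\SpTn$.
For $X \in \DD$, possibly carrying a group action, we write
\[
	d(X) = \dim_{\KK(n)_*} \KK(n)_*X,
	\qquad \KK(n)_* = \Fp[v_n^{\pm1}].
\]
\end{notn}

The number $d(X)$ is finite by dualizability, and $d(X \otimes Y) = d(X)d(Y)$.
If $d(X) = 0$ then $X = 0$, by \ref{nil} applied to the endomorphism ring $X \otimes X^\vee$.

To compare $d(X)$ with the class of $X$, we will cut a summand out of a tensor power of $X$.

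\begin{prop}\label{idempotent}
For every integer $a \geq 1$ there are $k \geq 1$ and an idempotent $e \in \ZZ_{(p)}[\Sigma_k]$ such that $e(\QQ^a)^{\otimes k} \neq 0$, while $e$ annihilates every $\Fp[\Sigma_k]$-module of dimension at most $(a/12)^k$.
\end{prop}

\begin{proof}
Take the Young diagram with rows of lengths $(p-1)a, (p-1)(a-1), \dots, p-1$.
It has $k = (p-1)a(a+1)/2$ boxes.
A box with leg length $\ell$ has arm length $(p-1)\ell + u$ for some $0 \leq u \leq p-2$.
Its hook length $p\ell + u + 1$ is therefore prime to $p$ and less than $pa$.
Let $h$ be the product of the hook lengths, and let $e \in \ZZ_{(p)}[\Sigma_k]$ be the Young symmetrizer divided by $h$.
Then $e$ is idempotent, $\QQ[\Sigma_k]e$ is absolutely irreducible of dimension $k!/h$, and $e(\QQ^a)^{\otimes k} \neq 0$ because the diagram has $a$ rows \cite[Lectures 4 and 6]{FH}.

An absolutely irreducible representation whose dimension is divisible by the $p$-part of the order of the group stays irreducible modulo $p$ \cite[\S 16.4]{Ser}.
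So $\Fp[\Sigma_k]e$ is simple, and it embeds in every module $M$ for which $eM = \Hom_{\Sigma_k}(\Fp[\Sigma_k]e, M)$ is nonzero.
Such a module has dimension at least
\[
	\frac{k!}{h} \geq \Big(\frac{k}{3pa}\Big)^k = \Big(\frac{(p-1)(a+1)}{6p}\Big)^k > \Big(\frac{a}{12}\Big)^k. \qedhere
\]
\end{proof}

Since $\DD^{\BB G}$ is $p$-local and idempotent complete, an idempotent $e \in \ZZ_{(p)}[\Sigma_k]$ splits off a summand $eY$ from every object $Y \in \DD^{\BB G}$ with a $\Sigma_k$-action.
The functor $Y \mapsto eY$ is a retract of the forgetful functor, and so is exact.

\begin{prop}\label{schur}
Let $G$ be a finite $p$-group and let $e \in \ZZ_{(p)}[\Sigma_k]$ be an idempotent.
For $X \in \DD^{\BB G}$, the element $s(X) = [eX^{\otimes k}] \in R(G)$ depends only on the class of $X$ in $\Kbar(G)$.
\end{prop}

\begin{proof}
Consider the monoid of isomorphism classes of $\DD^{\BB G}$ under direct sum.
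Impose the relations $X \sim X' \oplus X''$ for cofiber sequences $X' \to X \to X''$, and $\Ind_H^G W \sim 0$ for $H \neq G$.
The quotient monoid is a group, as $X \oplus \Sigma X \sim 0$, and so it is $\Kbar(G)$.
It is therefore enough to check that, for every $U \in \DD^{\BB G}$,
\[
	s(U \oplus X) = s(U \oplus X' \oplus X'')
	\qquad\text{and}\qquad
	s(U \oplus \Ind_H^G W) = s(U).
\]
The two-step filtration $U \oplus X' \to U \oplus X$ induces a finite $\Sigma_k$-equivariant filtration of $(U \oplus X)^{\otimes k}$ with associated graded $(U \oplus X' \oplus X'')^{\otimes k}$.
Applying the exact functor $e(-)$ gives the first equality.

For the second, expand $(U \oplus \Ind_H^G W)^{\otimes k}$ as a sum indexed by the $(G \times \Sigma_k)$-set $(\mathrm{pt} \sqcup G/H)^k$.
The unique $G$-fixed point contributes $U^{\otimes k}$.
Every other orbit contributes an object $Y$ induced from a subgroup of $G \times \Sigma_k$ that does not contain $G$.
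We must show that $[eY] = 0$ in $R(G)$.

Let $C \leq \Sigma_k$ be cyclic of order prime to $p$.
Every subgroup of $G \times C$ is a product $H' \times C'$, since the orders of $G$ and $C$ are coprime.
So the restriction of $Y$ to $G \times C$ is a sum of objects $\Ind_{H' \times C'}^{G \times C} Y'$ with $H' \neq G$.
Then $Y_{hC}$ is the sum of the objects $\Ind_{H'}^G (Y'_{hC'})$, and its class in $R(G)$ is zero.
In other words, the homomorphism
\[
	\QQ \otimes \KK_0(\ZZ_{(p)}[\Sigma_k]) \longrightarrow R(G),
	\qquad [P] \longmapsto [P \otimes_{\Sigma_k} Y],
\]
defined by letting idempotent matrices act on sums of copies of $Y$, kills the projective modules $\ZZ_{(p)}[C \backslash \Sigma_k]$.
These modules span the source.
Indeed, projective $\ZZ_{(p)}[\Sigma_k]$-modules are determined by their characters, which vanish on elements of order divisible by $p$ (\cite[\S\S 16.1--16.2]{Ser}, \cite[\S 32]{CR}).
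The characters $\Ind_C^{\Sigma_k} 1$ span all rational class functions with this vanishing property, by induction on $|C|$, because any two generators of $C$ are conjugate in $\Sigma_k$.
Hence the homomorphism is zero, and taking $P = e\ZZ_{(p)}[\Sigma_k]$ gives $[eY] = 0$.
\end{proof}

\begin{prop}\label{bound}
Let $G$ be a finite $p$-group with $R(G) \neq 0$.
If the class of $X \in \DD^{\BB G}$ in $R(G)$ is a rational number $q$, then $q \leq d(X)$.
\end{prop}

\begin{proof}
We may assume that $q > 0$.
It suffices to prove that $q < 12\,d(X)$, since this applied to $X^{\otimes j}$ gives $q^j < 12\,d(X)^j$ for all $j \geq 1$.

Suppose instead that $q \geq 12\,d(X)$.
Choose $N \geq 1$ such that $a = Nq$ is an integer and $[X^{\oplus N}] = [\one^{\oplus a}]$ already in $\Kbar(G)$.
Take $k$ and $e$ as in Proposition~\ref{idempotent}.
In each degree, the $\KK(n)$-homology of $(X^{\oplus N})^{\otimes k}$ is an $\Fp[\Sigma_k]$-module of dimension at most $(N d(X))^k \leq (a/12)^k$, so it is annihilated by $e$.
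Thus $e(X^{\oplus N})^{\otimes k} = 0$.
On the other hand, $e(\one^{\oplus a})^{\otimes k} \simeq \one^{\oplus c}$, where $c = \dim e(\QQ^a)^{\otimes k} > 0$.
Proposition~\ref{schur} now gives $c = 0$ in the nonzero $\QQ$-algebra $R(G)$, a contradiction.
\end{proof}

We will apply this bound to homotopy orbits.
The following estimate is where the value of $n$ enters.

\begin{prop}\label{orbits}
Let $A$ be an elementary abelian $p$-group and let $X \in \DD^{\BB A}$.
Then $X_{hA}$ is dualizable, and $d(X_{hA}) \leq |A|^n d(X)$.
\end{prop}

\begin{proof}
By \ref{tate}, the functor $\hom(X_{hA}, -) \simeq (X^\vee \otimes -)^{hA}$ on $\SpTn$ preserves colimits, so $X_{hA}$ is dualizable.

For the inequality we may take orbits one factor at a time, so let $A = C_p$.
Then $M = \KK(n)^*(X_{hA})$ is a module of dimension $d(X_{hA})$ over $\KK(n)^*$, and it carries an action of $\KK(n)^*(\BB C_p) = \KK(n)^*[x]/x^{p^n}$, where $x$ is the Euler class of a faithful complex character.
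The unit circle $S^1$ of this character has one free $0$-cell and one free $1$-cell, so the Gysin sequence gives
\[
	\dim \ker(x \colon M \to M) + \dim \coker(x \colon M \to M) = d\big((X \otimes S^1_+)_{hA}\big) \leq 2\,d(X).
\]
The two terms on the left are equal because $M$ is finite dimensional.
Hence $\dim M/xM \leq d(X)$, and $x^{p^n} = 0$ gives $\dim M \leq p^n d(X)$.
\end{proof}

Combining the last two propositions yields the counting inequality.
We write $\Gamma_\alpha \leq G \times A$ for the graph of a homomorphism $\alpha \colon G \to A$.

\begin{prop}\label{count}
Let $G$ and $A$ be elementary abelian $p$-groups with $R(G) \neq 0$, and let $Z$ be a finite $(G \times A)$-complex.
Assume that every subgroup $H \leq G \times A$ which surjects onto $G$ and is not a graph satisfies $\chi(Z^H) = 0$ or $R(H) = 0$.
Then
\[
	\sum_{\alpha \colon G \to A} \chi(Z^{\Gamma_\alpha}) \leq |A|^{n+1}\, d(\one[Z]).
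\]
\end{prop}

\begin{proof}
Inflate $\varepsilon_G$ to $G \times A$, so that its mark is $1$ at the subgroups surjecting onto $G$ and $0$ at the others.
Comparing marks, we have
\[
	\varepsilon_G \cdot \Big( [Z] - \frac{1}{|A|} \sum_\alpha \chi(Z^{\Gamma_\alpha})\, [(G \times A)/\Gamma_\alpha] \Big)
	= \sum_H \frac{\chi(Z^H)}{[G \times A : H]} \Ind_H^{G \times A} \varepsilon_H
\]
in $\QQ \otimes \Burn(G \times A)$, where $H$ runs over the subgroups in the statement.
By the assumption and \eqref{eps}, the right side maps to zero in $\QQ \otimes \KK_0(\DD^{\BB(G \times A)})$.

By Proposition~\ref{orbits}, homotopy orbits define a functor $(-)_{hA} \colon \DD^{\BB(G \times A)} \to \DD^{\BB G}$, which is exact and $\DD^{\BB G}$-linear.
It takes $\one[(G \times A)/\Gamma_\alpha]$ to $\one$, because $A$ acts freely and transitively on $(G \times A)/\Gamma_\alpha$.
Applying it to the left side, and using that $\varepsilon_G = 1$ in $R(G)$, we obtain
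\[
	\big[\one[Z]_{hA}\big] = \frac{1}{|A|} \sum_\alpha \chi(Z^{\Gamma_\alpha})
	\quad \text{in } R(G).
\]
By Propositions~\ref{bound} and~\ref{orbits}, this number is at most $|A|^n d(\one[Z])$.
\end{proof}

We use this inequality twice, once for each alternative in its hypothesis.

\begin{prop}\label{large}
$R(C_p^{2k}) = 0$ for all sufficiently large $k$.
\end{prop}

\begin{proof}
Let $G = A = \Fp^k \times \Fp^k$, and let $\zeta \in \mathbb{C}$ be a primitive $p$-th root of unity.
On the space $W$ of functions $f \colon \Fp^k \to \mathbb{C}$, the operators
\[
	(\rho(u,v)f)(t) = \zeta^{v \cdot t} f(t+u)
\]
form a projective representation of $G$.
The commutator of $\rho(g)$ and $\rho(g')$ is the scalar $\zeta^{\omega(g,g')}$, where $\omega$ is the standard symplectic form.
The operators $\varphi \mapsto \rho(g)\varphi\rho(h)^{-1}$ on $\End(W)$ then form a projective representation of $G \times A$, whose commutators are given by the symplectic form $\omega \oplus (-\omega)$.
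They define a smooth action of $G \times A$ on
\[
	Z = \mathbb{P}(\End(W)) \cong \mathbb{CP}^{|G|-1}.
\]
This is a finite $(G \times A)$-complex \cite{Ill}, and $d(\one[Z]) = |G|$.

If $H \leq G \times A$ is not isotropic, its operators have no common eigenvector, so $Z^H$ is empty.
If $H$ is isotropic, they are simultaneously diagonalizable.
In that case $Z^H$ is the disjoint union of the projectivized joint eigenspaces, so $\chi(Z^H) = \dim\End(W) = |G|$.

An isotropic subgroup has order at most $|G|$, so if it surjects onto $G$ then it is a graph.
Moreover, $\Gamma_\alpha$ is isotropic exactly when $\alpha$ preserves $\omega$.
If $R(G) \neq 0$, Proposition~\ref{count} therefore applies, and after dividing by $|G|$ it gives
\[
	|\mathrm{Sp}_{2k}(\Fp)| \leq p^{2k(n+1)}.
\]
Permuting coordinates shows that the left side is at least $k!$, so this fails for large $k$.
\end{proof}

\begin{thm}[Theorem~\ref{swan-intro}]\label{swan}
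$R(C_p^{n+2}) = 0$.
\end{thm}

\begin{proof}
Otherwise, by Proposition~\ref{large}, there is some $r \geq n+2$ with $R(C_p^r) \neq 0$ and $R(C_p^{r+1}) = 0$.
Take $G = C_p^r$, $A = C_p$ and $Z = \mathrm{pt}$.
The only subgroup of $G \times A$ which surjects onto $G$ and is not a graph is the whole group $C_p^{r+1}$.
So Proposition~\ref{count} gives
\[
	p^r = |\Hom(G, C_p)| \leq p^{n+1},
\]
which contradicts $r \geq n+2$.
\end{proof}

It remains to pass from $\SpTn^\dbl$ to arbitrary $\Lnf$-local categories.
These are the categories whose mapping spectra are $\Lnf$-local, or equivalently the modules over $\Perf(\Lnf\Sph)$.

\begin{thm}[Theorem~\ref{main-intro}]\label{main}
Let $n \geq 0$, and let $\CC \in \Catperf$ be $\Lnf$-local.
Then $\LTm\KK(\CC) = 0$ whenever $m \geq n+2$.
\end{thm}

\begin{proof}
Since $\KK(\CC)$ is a $\KK(\Lnf\Sph)$-module, for each $n$ it suffices to treat $\CC = \Perf(\Lnf\Sph)$.
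We argue by induction on $n$.

For $n = 0$, take $\DD = \Perf(\Sph[1/p])$ and $G = C_p^2$.
For $H \leq G$, the averaging idempotent $e_H \in \ZZ[1/p][G]$ splits $\one[G/H]$ off $\one[G]$.
As $H$ runs over the $p+1$ subgroups of order $p$, the idempotents $e_H - e_G$ together with $e_G$ are orthogonal and sum to $1$.
Hence
\[
	\big[\one[G]\big] = 1 + \sum_H \big(\big[\one[G/H]\big] - 1\big),
\]
which in $R(G)$ reads $0 = -p$.
So $R(G) = 0$, and Proposition~\ref{criterion} applies.

Now let $n \geq 1$, and let $V$ be a finite $p$-local spectrum of type $n$.
Recall that a spectrum is $L_{n-1}^f$-local if and only if its tensor product with $V$ is zero, and that $\Lnf V \simeq L_{\TT(n)}V$ is a compact generator of $\SpTn$.
The thick subcategory $\MM$ of spectra generated by $\Lnf V$ is thus the category of compact objects of $\SpTn$, and we have full inclusions
\[
	\Perf(\Lnf\Sph) \supseteq \MM \subseteq \SpTn^\dbl.
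\]
Tensoring with $V$ carries both outer categories into $\MM$.
On the left this can be checked on the unit.
On the right it holds because the tensor product of a compact object with a dualizable one is compact.
Consequently $V$ annihilates both idempotent completed Verdier quotients by $\MM$, so these quotients are $L_{n-1}^f$-local.
By induction their K-theories are $\TT(m)$-acyclic, and the two localization sequences give
\[
	\LTm\KK(\Lnf\Sph) \simeq \LTm\KK(\MM) \simeq \LTm\KK(\SpTn^\dbl).
\]
(Connective and nonconnective K-theory agree $\TT(m)$-locally.)
The last term is zero by Theorem~\ref{swan} and Proposition~\ref{criterion}.
\end{proof}

\begin{thebibliography}{CMNN24}

\bibitem[AL20]{AL}
G.~Arone and K.~Lesh,
\emph{Fixed points of coisotropic subgroups of $\Gamma_k$ on decomposition spaces},
Homology Homotopy Appl. 22 (2020).

\bibitem[AR08]{AR}
C.~Ausoni and J.~Rognes,
\emph{The chromatic red-shift in algebraic K-theory},
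Enseign. Math. 54 (2008).

\bibitem[BM26]{BM}
S.~Ben-Moshe,
\emph{The redshift bound from Quillen--Lichtenbaum},
arXiv:2608.02180.

\bibitem[BCSY23]{BCSY}
S.~Ben-Moshe, S.~Carmeli, T.~M.~Schlank and L.~Yanovski,
\emph{Chromatic cardinalities via redshift},
arXiv:2310.00275.

\bibitem[BGT13]{BGT}
A.~J.~Blumberg, D.~Gepner and G.~Tabuada,
\emph{A universal characterization of higher algebraic K-theory},
Geom. Topol. 17 (2013).

\bibitem[CMNN24]{CMNN}
D.~Clausen, A.~Mathew, N.~Naumann and J.~Noel,
\emph{Descent and vanishing in chromatic algebraic K-theory via group actions},
Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024); arXiv:2011.08233.

\bibitem[COT24]{COT}
K.~Coulembier, V.~Ostrik and D.~Tubbenhauer,
\emph{Growth rates of the number of indecomposable summands in tensor powers},
Algebr. Represent. Theory 27 (2024).

\bibitem[CR81]{CR}
C.~W.~Curtis and I.~Reiner,
\emph{Methods of Representation Theory}, Vol.~I,
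Wiley, 1981.

\bibitem[FH91]{FH}
W.~Fulton and J.~Harris,
\emph{Representation Theory: A First Course},
Springer, 1991.

\bibitem[HW22]{HW}
J.~Hahn and D.~Wilson,
\emph{Redshift and multiplication for truncated Brown--Peterson spectra},
Ann. of Math. 196 (2022).

\bibitem[HKR00]{HKR}
M.~J.~Hopkins, N.~J.~Kuhn and D.~C.~Ravenel,
\emph{Generalized group characters and complex oriented cohomology theories},
J. Amer. Math. Soc. 13 (2000).

\bibitem[HS98]{HS}
M.~J.~Hopkins and J.~H.~Smith,
\emph{Nilpotence and stable homotopy theory II},
Ann. of Math. 148 (1998).

\bibitem[Ill78]{Ill}
S.~Illman,
\emph{Smooth equivariant triangulations of $G$-manifolds for $G$ a finite group},
Math. Ann. 233 (1978).

\bibitem[Kuh04]{Kuhn}
N.~J.~Kuhn,
\emph{Tate cohomology and periodic localization of polynomial functors},
Invent. Math. 157 (2004).

\bibitem[KL24]{KL}
N.~J.~Kuhn and C.~J.~R.~Lloyd,
\emph{Chromatic fixed point theory and the Balmer spectrum for extraspecial 2-groups},
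Amer. J. Math. 146 (2024); arXiv:2008.00330.

\bibitem[LMMT24]{LMMT}
M.~Land, A.~Mathew, L.~Meier and G.~Tamme,
\emph{Purity in chromatically localized algebraic K-theory},
J. Amer. Math. Soc. 37 (2024); arXiv:2001.10425.

\bibitem[Mat16]{Mat}
A.~Mathew,
\emph{The Galois group of a stable homotopy theory},
Adv. Math. 291 (2016).

\bibitem[MNN15]{MNN}
A.~Mathew, N.~Naumann and J.~Noel,
\emph{On a nilpotence conjecture of J.~P.~May},
J. Topol. 8 (2015); arXiv:1403.2023.

\bibitem[Mit90]{Mit}
S.~A.~Mitchell,
\emph{The Morava K-theory of algebraic K-theory spectra},
K-Theory 3 (1990).

\bibitem[Rav92]{Rav}
D.~C.~Ravenel,
\emph{Nilpotence and Periodicity in Stable Homotopy Theory},
Princeton University Press, 1992.

\bibitem[Ser77]{Ser}
J.-P.~Serre,
\emph{Linear Representations of Finite Groups},
Springer, 1977.

\end{thebibliography}

\end{document}
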